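\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\vol}{vol}
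\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Cox rings and the cone conjecture for Calabi--Yau varieties with a large Hodge number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Calabi--Yau variety of dimension $n\geq3$. Suppose that one of its Hodge numbers $h^{i,1}$, for instance its Picard number, exceeds $(2n)^{9n^2}$. We prove that $\Bir(X)$ has a rational polyhedral fundamental domain on the rational hull of the effective cone. Given the recently announced existence of good minimal models, we deduce the Morrison--Kawamata cone conjecture for $X$, for both the movable and the nef cone, and we show that the Cox ring of $X$ is finitely generated exactly when $\Bir(X)$ is finite. No embedding, fibration or automorphism of $X$ is assumed.
\end{abstract}

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{\textit{2020 Mathematics Subject Classification.} Primary 14J32, 14E30; Secondary 14C20, 14E07, 14G17, 14M25.

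\textit{Key words and phrases.} Calabi--Yau varieties, Cox rings, cone conjecture, Seshadri constants, Frobenius morphism.}
\endgroup

\section*{Introduction}

By the work of Hu and Keel \cite{HK}, a variety with finitely generated Cox ring has rational polyhedral effective and movable cones. For a Calabi--Yau variety $X$ this forces the group $\Bir(X)$ to be finite, and one expects that there is no other obstruction to finite generation. The precise prediction is the cone conjecture of Morrison and Kawamata \cite{Mor,Kaw97}. It asks for rational polyhedral fundamental domains for the action of $\Bir(X)$ on $\overline{\Mov}(X)\cap\Eff(X)$ and for the action of $\Aut(X)$ on $\Nef(X)\cap\Eff(X)$.

The conjecture is known for surfaces, abelian varieties and hyperk\"ahler manifolds; see the survey \cite{LOP}. F.~Xu \cite{FXu} has recently proved it for rationally connected klt Calabi--Yau pairs, assuming the existence of good minimal models. For Calabi--Yau varieties in the strict sense, the available results mostly concern explicit constructions \cite{CO,Wan,Yan}, or assume that the group is already large \cite{LP}. Our starting point is the paper of Artebani, Laface and Ugaglia \cite{ALU} on anticanonical hypersurfaces in smooth toric Fano varieties. In ambient dimensions three and four they show that either the Cox ring is finitely generated or $\Bir(X)$ is infinite, and they prove the cone conjecture for a series of examples of Picard number three.

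We prove both the dichotomy and the conjecture under a hypothesis which involves only the Hodge numbers. In this paper a \emph{Calabi--Yau variety} is a $\Q$-factorial terminal complex projective variety $X$ of dimension $n\geq3$ such that $K_X\sim0$ and
\[
H^0(X_{\rm reg},\Omega^i\otimes M)=0\qquad\text{for $0<i<n$ and all torsion classes $M\in\Cl(X)$.}
\]
This includes all projective manifolds with holonomy $\mathrm{SU}(n)$ and the minimal models of Batyrev's toric hypersurfaces. For singular $X$ the numbers $h^{i,1}(X)$ are defined in Section~\ref{sec:prel}, and $h^{1,1}(X)\geq\rho(X)$ always holds. We say that $X$ \emph{has a large Hodge number} if
\[
h^{i,1}(X)>(2n)^{9n^2}\qquad\text{for some }0<i<n.
\]
We write $\Eff^+(X)$ for the cone generated by the rational pseudo-effective classes. Some statements use the following hypothesis.
\begin{itemize}
\item[(GMM)] Every projective klt pair of dimension at most $n$ with pseudo-effective log canonical divisor has a good minimal model.
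\end{itemize}
A proof of (GMM) in all dimensions is given in the preprint \cite{OAI}. As in \cite{FXu}, we indicate which statements depend on it.

\begin{introthm}\label{thm:cone}
Let $X$ be a Calabi--Yau variety with a large Hodge number. Then $\Bir(X)$ has a rational polyhedral fundamental domain on $\Eff^+(X)$. Under {\rm(GMM)} the following hold as well.
\begin{itemize}
\item[(i)] $\Eff^+(X)=\Eff(X)$, and the movable cone conjecture holds for $X$.
\item[(ii)] $X$ has finitely many minimal models up to isomorphism, and the nef cone conjecture holds for each of them.
\item[(iii)] The Cox ring of $X$ is finitely generated if and only if $\Bir(X)$ is finite.
\end{itemize}
\end{introthm}

The threshold is the exponential of a polynomial in $n$, while Picard numbers of Calabi--Yau manifolds can grow doubly exponentially. In Section~\ref{sec:toric} we give smooth examples in every dimension $n\geq14$. We have not optimized the threshold. Theorem~\ref{thm:cone} applies to no known threefold or fourfold, and we do not settle the conjecture for small Hodge numbers.

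Our second result is the main step. It resembles Hermite's bound for the shortest vector of a lattice: a divisor of large volume contains a large multiple of an integral class.

\begin{introthm}\label{thm:short}
There is a constant $\delta=\delta(n)>0$ with the following property. Let $X$ be an $n$-dimensional Calabi--Yau variety with a large Hodge number, and let $D$ be a big $\Q$-divisor on $X$. Then there is a pseudo-effective integral Weil divisor $M\not\equiv0$ such that
\[
D-\delta\vol(D)^{1/n}M
\]
is pseudo-effective. Under {\rm(GMM)} one can choose $M$ so that a positive multiple of it is effective.
\end{introthm}

Since $\delta$ depends only on $n$, we also obtain an unconditional finiteness statement.

\begin{introthm}\label{thm:bounded}
The $n$-dimensional Calabi--Yau varieties with a large Hodge number are birational to members of a bounded family of varieties with canonical singularities and trivial canonical class.
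\end{introthm}

To prove Theorem~\ref{thm:short} we replace $D$ by an ample divisor on a minimal model and consider its successive minima, in the sense of Ambro and Ito \cite{AI}. If they are far apart, the variety is fibred, as in the work of Nakamaye and Hwang--Keum \cite{Nak,HwK}. We show that the canonical class of the resulting foliation can be taken for $M$. If they are comparable, we show that a bounded twist of the cotangent sheaf is positive. We then use the Frobenius morphism to turn a large group $H^1(\Omega^i)$ into an effective divisor of bounded degree.

The closest earlier work on this second case is that of K.~Xu \cite{KXu}. It shows, using jets along the diagonal, that lower bounds for normalized Seshadri constants in codimension one control cohomology, and it deduces that the numbers $h^{i,1}$ are bounded in each dimension. Sections~\ref{sec:bal} and~\ref{sec:short} rest on the same principle. We need a threshold far below the largest Hodge numbers which actually occur, and we give an independent argument.

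The paper is organized as follows. Section~\ref{sec:prel} contains preliminary lemmas. Sections~\ref{sec:unbal} and~\ref{sec:bal} study the two kinds of polarizations, and Section~\ref{sec:short} completes the proof of Theorem~\ref{thm:short}. Theorems~\ref{thm:cone} and~\ref{thm:bounded} are deduced in Section~\ref{sec:cone}. Section~\ref{sec:toric} returns to toric hypersurfaces.

\section{Preliminaries}\label{sec:prel}

In this section we fix notation and define the Hodge numbers which we use. We then recall the stability of the cotangent sheaf and prove an elementary bound for spaces of sections.

\subsection{Minimal models and Hodge numbers}

Let $X$ be a Calabi--Yau variety. A resolution of $X$ has no nonzero holomorphic $1$-form. Hence $\Cl(X)$ is finitely generated and numerically trivial classes are torsion. We denote by $\Lambda\subseteq N^1(X)_\R$ the lattice of classes of Weil divisors. We write $\alpha\leq\beta$ if $\beta-\alpha$ is pseudo-effective, and we call a class \emph{$\Q$-effective} if a positive multiple of it is effective. The symbol $C_n$ stands for positive constants depending only on $n$. For $\Q$-twisted bundles $\mathcal E\langle D\rangle$ we follow \cite{Laz}.

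A $\Q$-factorial terminal minimal model $Y$ of $X$ is isomorphic to $X$ in codimension one. It is again a Calabi--Yau variety, with the same lattice $\Lambda$ and the same effective cone. We write $Y^\circ$ for its smooth locus, whose complement has codimension at least three, and $\Omega$ for the cotangent bundle of $Y^\circ$.

Let $\widetilde X\to X$ be a resolution which is an isomorphism over an open set $U$ whose complement has codimension at least two. We define $h^{i,1}(X)$ as the dimension of the image of
\[
H^1(\widetilde X,\Omega^i_{\widetilde X})\longrightarrow H^1(U,\Omega^i_U).
\]
Restriction to the complement of a subset of codimension two in $U$ is injective on $H^1$. The pullback and trace maps between two resolutions are the identity over $U$. So the definition does not depend on $U$, on $\widetilde X$, or on the minimal model, and
\begin{equation}\label{eq:hodge}
h^1(Y^\circ,\Omega^i)\geq h^{i,1}(X)
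\end{equation}
for every minimal model $Y$. For smooth $X$ we recover the usual Hodge number. Restricting divisor classes to a general complete intersection surface gives $h^{1,1}(X)\geq\rho(X)$.

\subsection{The cotangent sheaf}

By \cite{CP}, applied to a resolution, every torsion-free quotient of $\Omega$ has pseudo-effective determinant. Since $\det\Omega$ is trivial, $\Omega$ is semistable of degree zero with respect to every movable curve class. Harder--Narasimhan filtrations exist for such classes, and $\mu_{\max}$ is additive on tensor products \cite{GKP}.

\begin{lemma}\label{lem:fol}
Let $\cF$ be the foliation defined by a dominant rational map $Y\dashrightarrow B$ with irreducible general fibre, where $0<\dim B<n$. Then $K_\cF$ is a nonzero pseudo-effective element of $\Lambda$. Under {\rm(GMM)} it is $\Q$-effective.
\end{lemma}

\begin{proof}
The class $K_\cF$ is the determinant of a quotient of $\Omega$, so it is pseudo-effective. The determinant of the conormal sheaf gives a nonzero section of $\Omega^{\dim B}(K_\cF)$, so $K_\cF$ is not torsion.

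For the last assertion choose an equidimensional model $Y'\to B$, with $Y'$ normal and dominating $Y$, and $B$ smooth. By Abhyankar's lemma there is an alteration $B_1\to B$, with $B_1$ smooth, such that the normalized pullback $Y_1\to B_1$ has reduced fibres above the codimension one points of $B$. Away from a subset of $Y'$ of codimension two, $Y_1\to Y'$ is finite and $K_{Y_1/B_1}$ is the pullback of the canonical class of the foliation. The general fibre is not uniruled, so under (GMM) it has a good minimal model. For such a fibre space the relative canonical class has nonnegative Iitaka dimension, by \cite[Thm.~1.1]{Kaw85}. We apply this to a resolution of $Y_1$ and push forward to $Y$.
\end{proof}

\subsection{A bound for spaces of sections}

The next lemma is an estimate of Le Potier--Simpson type. It holds over any algebraically closed field.

\begin{lemma}\label{lem:sections}
Let $Z$ be an integral projective variety of dimension $d\geq2$, embedded by a very ample divisor $H$. Let $\mathcal E$ be a vector bundle on an open subset $Z^\circ$ whose complement has codimension at least two. Assume that $\mathcal E^\vee\langle tH\rangle$ is nef on a general curve section of $Z$, where $t\geq0$. If a subspace $R\subseteq H^0(Z^\circ,\mathcal E)$ generates a subsheaf of rank $\rho$, then
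\[
\dim R\leq\rho\cdot H^d\cdot\frac{(t+d)^d}{d!}.
\]
\end{lemma}

\begin{proof}
A general linear space of codimension $d$ meets $Z$ transversally in $H^d$ points, near which $R$ generates a subbundle. Suppose that $s\in R$ vanishes to order greater than $t$ at all of them. A general curve section through these points is integral of degree $H^d$, and $s$ has more than $tH^d$ zeros on it. By the nefness assumption $s$ vanishes on this curve. These curves sweep out $Z$, so $s=0$. Therefore $\dim R\leq\rho H^d\binom{\lfloor t\rfloor+d}{d}$.
\end{proof}

\section{Unbalanced polarizations}\label{sec:unbal}

Let $L$ be an ample $\Q$-divisor on a Calabi--Yau variety $Y$. This section treats the case in which the successive minima of $L$ are far apart. We find a gap between them, show that it comes from a fibration, and bound the canonical class of the foliation. No hypothesis on Hodge numbers is needed.

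\subsection{Successive minima}

Below, $k$ is a sufficiently divisible positive integer. For $x\in Y^\circ$ and $t\geq0$, let $B_t(x)$ be the common zero locus of all sections $s\in H^0(kL)$, for all $k$, with $\ord_xs>tk$. The successive minima $\eps_1\geq\dots\geq\eps_n>0$ of $L$ are characterized, for $x$ very general, by
\[
\dim_xB_t(x)>n-i\iff t\geq\eps_i .
\]
The last one is the Seshadri constant of $L$ at $x$, and the first one is the supremum of the numbers $\ord_x(s)/k$. Ambro and Ito \cite{AI} prove that
\begin{equation}\label{eq:AI}
\eps_1\cdots\eps_n\leq L^n\leq\eps_1^n .
\end{equation}
We also use the differentiation lemma of Ein, K\"uchle and Lazarsfeld (\cite[Prop.~2.3]{EKL}; see also \cite[\S3]{AI}). If $x$ is very general and $y$ lies on a component of $B_t(x)$ through $x$, then
\begin{equation}\label{eq:EKL}
\ord_ys\geq\ord_xs-tk\qquad\text{for all }s\in H^0(kL).
\end{equation}

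\subsection{The foliation attached to a gap}

For the rest of the paper we put $w=(4n^3)^n$.

\begin{proposition}\label{prop:unbal}
If $\eps_1\geq\frac w2\eps_n$, then there is a foliation $\cF$ as in Lemma~\ref{lem:fol} such that $\eps_1K_\cF\leq nwL$.
\end{proposition}

\begin{proof}
\emph{Step 1: a gap.}
Fix $k\gg0$ and a very general point $x$, and put $N=h^0(kL)$. The leading forms at $x$ of the sections of $kL$ span a graded space $G$ of polynomials on $T_xY$, of dimension $N$. For $0\neq v\in T_xY$ let $\deg_vf$ be the largest $j$ with $\partial_v^jf\neq0$. For a form $f$ this is $\deg f$ minus the multiplicity of $f$ at $v$. By \eqref{eq:EKL},
\begin{equation}\label{eq:cone}
\deg_vf\leq tk\qquad\text{for $f\in G$ and $v$ in the tangent cone of $B_t(x)$ at $x$.}
\end{equation}
Let $d(v)$ be the minimum of $\frac1{Nk}\sum\deg_vf_j$ over all bases $f_1,\dots,f_N$ of $G$. Choose successively $e_n,\dots,e_1$ so that $e_i$ minimizes $d$ outside $\langle e_{i+1},\dots,e_n\rangle$, and put $d_i=d(e_i)$. The tangent cone of $B_{\eps_i}(x)$ has dimension greater than $n-i$, so $d_i\leq\eps_i$.

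The subspace of $G$ defined by $\deg_{e_i}\leq2nd_ik$ has codimension at most $N/2n$. Intersecting these $n$ subspaces gives $N/2\leq\prod(2nd_ik+1)$. As $k$ is large, \eqref{eq:AI} yields
\[
\prod_{i=1}^n\frac{\eps_i}{d_i}\leq3\,n!\,(2n)^n .
\]
Let $b$ be the least index with $d_b\geq4n\eps_{b+1}$, and let $b=n$ if there is none. Each factor $\eps_i/d_i$ is at least $1$, and $n!<2(n/2)^n$. Hence
\begin{equation}\label{eq:gap}
\eps_1\leq3\,n!\,(2n)^n(4n)^{n-1}d_b<\tfrac w2\,d_b .
\end{equation}
Since $d_n\leq\eps_n$, the hypothesis forces $b<n$. Put $t=\eps_{b+1}$, so that $t\leq d_b/4n$.

\smallskip
\emph{Step 2: the fibration.}
We have $2t<\eps_b$, so $B_t(x)$ and $B_{2t}(x)$ both have dimension $n-b$ at $x$. Let $Z$ be a component of $B_t(x)$ through $x$ of this dimension. It is also a component of $B_{2t}(x)$. A very general point $y$ of $Z$ is very general in $Y$, and \eqref{eq:EKL} gives $B_t(y)\subseteq B_{2t}(x)$. Comparing dimensions, we find that $B_t(y)=Z$ near $y$.

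Thus, for very general $y$, the set $B_t(y)$ is smooth at $y$, and its component $Z_y$ through $y$ does not change when $y$ moves to a very general point of $Z_y$. The $Z_y$ are therefore the fibres of the rational map $y\mapsto[Z_y]$ to the Chow variety. Let $\cF$ be the associated foliation. By \eqref{eq:cone}, vectors tangent to $\cF$ at $x$ have $d(v)\leq t<d_b$, so $T_x\cF=\langle e_{b+1},\dots,e_n\rangle$. We conclude that
\begin{equation}\label{eq:two}
\deg_vf\leq tk\ \text{ for }v\in T_x\cF,\ f\in G,\qquad\qquad d(v)\geq d_b\ \text{ for }v\notin T_x\cF .
\end{equation}
These conditions are constructible, so they hold at all general points $x$.

\smallskip
\emph{Step 3: slopes.}
Let $\gamma$ be a movable curve class and put $m=K_\cF\cdot\gamma\geq0$. The conormal sheaf $\mathcal N\subseteq\Omega$ has degree $-m$. Let $\mathcal N/\mathcal N_1$ be the last quotient of its Harder--Narasimhan filtration. Since $\Omega$ is semistable,
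\[
\mu_{\max}(\mathcal N_1)\leq0,\qquad\mu_{\max}(\mathcal N/\mathcal N_1)\leq-m/n,\qquad\mu_{\max}(\Omega/\mathcal N)\leq m .
\]
In codimension one, $S^j\Omega$ has an increasing filtration, ordered lexicographically by $(a_2+a_3,a_3)$, with quotients
\[
S^{a_1}\mathcal N_1\otimes S^{a_2}(\mathcal N/\mathcal N_1)\otimes S^{a_3}(\Omega/\mathcal N).
\]
Such a quotient has $\mu_{\max}\leq m(a_3-a_2/n)$.

The trivial bundle $H^0(kL)\otimes\cO$ is filtered by the kernels of its maps to the jet bundles of $kL$. The quotients are subsheaves of the bundles $S^j\Omega(kL)$. Their degrees add up to zero, and their fibres at a general point $x$ are the graded pieces of $G$. Choose a homogeneous basis of $G$ adapted to the above filtrations, and let $a_2(f),a_3(f)$ be the indices of a basis element $f$. Then
\[
0\leq Nk\,L\cdot\gamma+m\sum_f\Big(a_3(f)-\frac{a_2(f)}n\Big).
\]
The first part of \eqref{eq:two} gives $a_3(f)\leq tk$. Choose $v\notin T_x\cF$ annihilated by $\mathcal N_1$. Then $\deg_vf\leq a_2(f)+a_3(f)$, so the second part gives $\sum(a_2(f)+a_3(f))\geq Nkd_b$. Hence
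\[
L\cdot\gamma\geq m\,\frac{d_b-(n+1)t}n\geq\frac{d_b}{2n}\,m\geq\frac{\eps_1}{nw}\,K_\cF\cdot\gamma ,
\]
by \eqref{eq:gap}. The cone of movable classes is dual to the pseudo-effective cone \cite{BDPP}, and the proposition follows.
\end{proof}

\section{Balanced polarizations}\label{sec:bal}

If Proposition~\ref{prop:unbal} does not apply, we can rescale $L$ so that $1<\eps_n\leq\eps_1<w$. We then call $L$ \emph{balanced}; note that $1<L^n<w^n$. In this section we show that $\Omega$ becomes positive after a twist by a bounded multiple of a balanced polarization, first at the general point and then in codimension one.

Fix a very ample multiple $H=hL$ such that $\Omega$ is semistable on general curve sections \cite{Fle}. The duals of all the bundles $S^j\Omega$ are then nef on these curves. Put
\[
c=2^{n+3}n^2,\qquad c'=2n^2c,\qquad r_j=\operatorname{rank}S^j\Omega .
\]

\subsection{Positivity at the general point}

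\begin{proposition}\label{prop:generic}
Let $L$ be balanced. There are positive integers $J_0,m_0$ with $m_0h\leq cJ_0$ such that the global sections of $S^{J_0}\Omega(m_0H)$ have no common zero on $\PP(\Omega_x)$, for general $x$.
\end{proposition}

\begin{proof}
Let $a=2^{n+1}n^2-1$, let $k\gg0$ be divisible by $h$, and put $N=h^0(kL)$ and $N'=\sum_{j\leq k}r_j$. Since $\eps_n>1$, the sections of $kL$ generate $k$-jets at a general point. Filter
\[
U=H^0(akL)\otimes H^0(kL)
\]
by the order of vanishing along the diagonal of $Y^\circ\times Y^\circ$. The $j$-th quotient is a space $R_j$ of sections of $S^j\Omega((a+1)kL)$. Let $\rho_j$ be the rank of the subsheaf it generates.

The elements of $U$ of order greater than $k$ generate a subsheaf of $\cO(akL)\otimes H^0(kL)$ of rank at most $N-N'$. By Lemma~\ref{lem:sections} they form a space of dimension at most $(N-N')a^nN(1+o(1))$. Now $\dim U=a^nN^2(1+o(1))$, and $N'/N$ has a positive limit. Applying the lemma also to the $R_j$, we obtain
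\[
a^nNN'(1+o(1))\leq\sum_{j\leq k}\dim R_j\leq(a+1)^nN(1+o(1))\sum_{j\leq k}\rho_j .
\]
Hence $\sum_{j\leq k}(r_j-\rho_j)\leq nN'/a$. The even $j$ in $[k/2,k]$ contribute more than a third of $N'$. So for one of them, say $j=2l$,
\begin{equation}\label{eq:corank}
r_{2l}-\rho_{2l}\leq\frac{3n}a\,r_{2l}\leq\frac{3n\,2^{n-1}}a\,r_l<\frac{r_l}n .
\end{equation}

We remove the common zeros by Cayley's process. For forms $f_1,\dots,f_n$ of degree $2l$ in $n$ variables, consider the form of degree $nl$
\[
[f_1,\dots,f_n](y)=\det\Big(\frac{\partial}{\partial y^{(\alpha)}_\beta}\Big)^{l}\ \prod_{\alpha=1}^nf_\alpha(y^{(\alpha)})\ \Big|_{y^{(1)}=\dots=y^{(n)}=y}.
\]
This operation is $\mathrm{SL}_n$-equivariant. Since $\det\Omega$ is trivial, it maps $R_{2l}^{\otimes n}$ to the sections of $S^{nl}\Omega(n(a+1)kL)$. The value of $[f_1,\dots,f_n]$ at a vector $v$ is a nonzero multiple of $\Delta(\partial_v^lf_1,\dots,\partial_v^lf_n)$, where $\Delta$ is the nonzero invariant $n$-linear form on $S^l\Omega_x$ given by the same operator. For $v\neq0$ the map $\partial_v^l\colon S^{2l}\Omega_x\to S^l\Omega_x$ is onto. In view of \eqref{eq:corank}, it is enough to show that $\Delta$ does not vanish on $W^{\otimes n}$ when $W\subseteq S^l\Omega_x$ has codimension $\kappa<r_l/n$.

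Choose an $\mathrm{SU}(n)$-invariant Hermitian product. Let $P_\alpha$ be the orthogonal projection onto the annihilator of $W$, acting on the $\alpha$-th tensor factor. As $S^l\Omega_x$ is irreducible, Schur's lemma gives $\|P_\alpha\Delta\|^2=(\kappa/r_l)\|\Delta\|^2$. If $\Delta$ vanished on $W^{\otimes n}$, then $\prod(1-P_\alpha)\Delta=0$. Since the $P_\alpha$ commute, we would get $\|\Delta\|^2\leq\sum\|P_\alpha\Delta\|^2<\|\Delta\|^2$, which is absurd.

We take $J_0=nl$ and $m_0h=n(a+1)k$. Their ratio is at most $4(a+1)=c$.
\end{proof}

Forms without common zeros generate an ideal which contains all forms of large degree. Multiplying the sections above with each other, and with sections of finitely many fixed bundles $S^j\Omega(mH)$, we find a constant $b_0$ such that
\begin{equation}\label{eq:gen}
S^J\Omega(mH)\text{ is generically generated whenever }J\geq0\text{ and }mh\geq cJ+b_0 .
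\end{equation}
This deduction is valid in every characteristic.

\subsection{Positivity in codimension one}

\begin{proposition}\label{prop:codim}
Let $L$ be balanced. Then either some prime divisor $A$ satisfies $A\leq C_nL$, or the following holds.
\begin{itemize}
\item[\rm(N)] There is a closed subset $Z\subseteq Y$ of codimension at least two such that $\Omega\langle4cL\rangle$ is nef on every complete curve in $Y^\circ$ not contained in $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $J$ large and divisible, so that $S^J\Omega(2cJL)$ is generically generated. View its sections as sections of $\cO(J)\otimes\cO(2cJL)$ on $P=\PP(\Omega)$. Let $\Sigma\subseteq P$ be the closed set where all of them have multiplicity at least $\mu_0=\lceil J/2n\rceil$. Its image is a proper closed subset of $Y^\circ$.

Suppose that this image contains a prime divisor $A$. Take a disc with coordinate $u$, transversal to $A$ at a general point. Take fibre coordinates $z_1,\dots,z_{n-1}$ centred at a point of $\Sigma$ over $u=0$. In every section, the coefficient of $z^\alpha$ is divisible by $u^{\mu_0-|\alpha|}$ for $|\alpha|<\mu_0$. The determinant of $r_J$ generically independent sections is a nonzero section of $2cJr_JL$, and it vanishes along $A$ to order at least
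\[
\sum_{|\alpha|<\mu_0}(\mu_0-|\alpha|)=\binom{\mu_0+n-1}n\geq\frac{(J/2n)^n}{n!}.
\]
Since $r_J\leq(2J)^{n-1}$, we get $A\leq C_nL$.

Otherwise let $Z$ be the closure of the image of $\Sigma$. Suppose that $\Omega\langle4cL\rangle$ is not nef on a complete curve in $Y^\circ$, with normalization $B$. Then $s=-\mu_{\min}(\Omega|_B)$ exceeds $4cL\cdot B$. So there is a smooth curve $B'\to P$, finite over $B$, such that
\[
-s\leq\deg\cO(1)|_{B'}<-s/2-2cL\cdot B,
\]
where degrees and slopes on $B'$ are divided by $\deg(B'/B)$. The bundle $\Omega|_B$ has degree zero, so $\mu_{\max}(\Omega|_B)\leq(n-1)s$. The relative cotangent bundle of $P$ embeds in $\Omega\otimes\cO(-1)$. It follows that $\mu_{\max}(\Omega_P|_{B'})\leq ns$. A section of multiplicity exactly $\mu$ along $B'$ has a nonzero leading term in $S^\mu\Omega_P\otimes\cO(J)\otimes\cO(2cJL)$ on $B'$. Hence $0\leq\mu ns-Js/2$. Thus $B'$ maps to $\Sigma$ and $B$ maps to $Z$, which proves (N).
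\end{proof}

Under (N), the bundles $\Omega^i\langle c'L\rangle$ with $0<i<n$ are ample on a general surface section of $Y$. Indeed, such a surface lies in $Y^\circ$ and meets $Z$ in finitely many points. Recall also that $(\Omega^i)^\vee\cong\Omega^{n-i}$.

\begin{lemma}\label{lem:degree}
Assume that $L$ is balanced and satisfies {\rm(N)}. If $A$ is a prime divisor with $A\cdot L^{n-1}\leq d$, then $\eta A\leq L$ for some $\eta=\eta(n,d)>0$.
\end{lemma}

\begin{proof}
Let $B$ be a general curve section of $A$. The map $\cO(-A)|_B\to\Omega|_B$ is nonzero and $\Omega^\vee\langle c'L\rangle$ is nef on $B$, so $-A\cdot B\leq c'L\cdot B$. For $0\leq j\leq k/c'$, Lemma~\ref{lem:sections} gives
\[
h^0(A\cap Y^\circ,kL-jA)\leq d\,\frac{(2k)^{n-1}}{(n-1)!}(1+o(1)).
\]
On the other hand $h^0(kL)\geq k^n/n!$ for $k\gg0$. So if $\eta<\min\{1/c',1/(2^nnd)\}$, some nonzero section of $kL$ vanishes along $A$ to order at least $\eta k$.
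\end{proof}

\section{Proof of Theorem~\ref{thm:short}}\label{sec:short}

The Hodge numbers enter only through the following proposition. We prove it in positive characteristic. The divisor will be the polar divisor of a meromorphic trivialization of a nonzero cohomology class.

\begin{proposition}\label{prop:divisor}
Assume that $L$ is balanced and satisfies {\rm(N)}, and that $h^1(Y^\circ,\Omega^i)>(2n)^{9n^2}$ for some $0<i<n$. Then $Y$ contains a prime divisor $A$ with $A\cdot L^{n-1}\leq C_n$.
\end{proposition}

\subsection{Reduction to positive characteristic}

Put $E=\Omega^i$ and $r=\operatorname{rank}E$, so that $3\leq r\leq2^n$ and $\det E$ is trivial. Spread $Y$ and $H$ out over a finitely generated subring of $\mathbb C$. After shrinking the base, the geometric fibres over closed points have the following properties.
\begin{itemize}
\item[(a)] $Y$ is integral, Cohen--Macaulay and smooth in codimension two, and $\det\Omega$ is trivial.
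\item[(b)] The conclusion of Proposition~\ref{prop:generic} holds, and hence so does \eqref{eq:gen}.
\item[(c)] $E^\vee\langle c'L\rangle$ is ample on a general surface section.
\item[(d)] There is a point $x\in Y^\circ$ at which every nonzero section of $mH$ has order at most $wmh$, for all $m$.
\item[(e)] $h^1(Y^\circ,E)>(2n)^{9n^2}$.
\end{itemize}
The first three are open conditions. For (d), blow up a very general point in characteristic zero, with exceptional divisor $E_x$. Since $\eps_1<w$, the class $L-wE_x$ is not pseudo-effective. It is therefore negative on a covering family of curves \cite{BDPP}, and we spread this family out. For (e), take an extension $0\to E\to\mathcal E\to\cO^{\oplus m}\to0$ given by $m>(2n)^{9n^2}$ independent classes. Its reflexive extension to $Y$ has no sections. On general fibres this sheaf is still reflexive and has no sections, so the $m$ classes stay independent.

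Prime divisors of bounded degree in the fibres form a bounded family. If they exist over a dense set of closed points, they exist on the geometric generic fibre. It is therefore enough to prove Proposition~\ref{prop:divisor} over $\overline{\mathbb F}_p$, assuming (a)--(e).

\subsection{Two estimates}

Let $q$ be a large power of $p$, and let $F$ be the corresponding iterate of the absolute Frobenius of $Y^\circ$. Set
\[
W_m=F_*\cO(mH),\qquad V_m=H^0(Y^\circ,W_m),\qquad N_m=\dim V_m,\qquad a=\Big\lfloor\frac q{4wh}\Big\rfloor .
\]
The bundles $W_m$ have rank $q^n$ and form a graded $\cO$-algebra. The algebra $\bigoplus V_m$ is the section ring of a Frobenius twist $Y'$ of $Y$. For $q\gg0$,
\begin{equation}\label{eq:N}
N_a\geq L^n\Big(\frac q{4nw}\Big)^n,\qquad N_{2a}\leq2^{n+1}N_a .
\end{equation}
If $m\leq3a$, then by (d) nonzero sections of $mH$ have order less than $q$ at $x$. So $V_m$ injects into the fibre of $W_m$ at $x$, and there is an exact sequence
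\begin{equation}\label{eq:Q}
0\longrightarrow V_m\otimes\cO\longrightarrow W_m\longrightarrow Q_m\longrightarrow0\qquad(m\leq3a).
\end{equation}

The Cartier operator on the fibres of the tangent bundle is a surjection
\[
S^{q+n(q-1)}\Omega\longrightarrow F^*\Omega\otimes(\det\Omega)^{q-1}\cong F^*\Omega .
\]
By \eqref{eq:gen} and the isomorphism $E^\vee\cong\Omega^{n-i}$, for $q\gg0$ we get that
\begin{equation}\label{eq:FE}
(F^*E^\vee)(mH)\text{ is generically generated for some $m$ with }mh\leq n^2cq=c'q/2 .
\end{equation}

\begin{lemma}\label{lem:h1}
For $q\gg0$ one has $h^1(Y^\circ,E\otimes W_a)\leq rL^n(rc'q)^n$.
\end{lemma}

\begin{proof}
Fix a power $q_1$ for which \eqref{eq:FE} holds, with Frobenius $F_1$ and twist $m_1>0$. Dualizing gives an injection $F_1^*E\to\cO(m_1H)^{\oplus r}$. Let $D\in|rm_1H|$ be the divisor of its determinant. Write $q=lq_1$ and $\mathcal G=(F^*E)(aH)$. Pulling back the injection and its adjugate, we obtain
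\[
\mathcal G\subseteq\cO((lm_1+a)H)^{\oplus r}\subseteq\mathcal G(lD).
\]
By (a), the middle term has the same $H^1$ on $Y^\circ$ as on $Y$, and this group vanishes for $q\gg0$. Therefore
\[
h^1(E\otimes W_a)=h^1(\mathcal G)\leq h^0(\mathcal G(lD)/\mathcal G).
\]
Filter the last sheaf by adding the prime components of $lD$ one at a time. The quotients have the form $\mathcal G(jD-D')|_{A}$, where $A$ is a component of $D$, $1\leq j\leq l$, and $D'$ is a subdivisor of $D$. By (c), the dual of such a bundle is nef on general curve sections of $A$ after a twist by
\[
\big(c'q+q+rc'q/2+O(1)\big)L .
\]
Since $c'+1+rc'/2<rc'$, Lemma~\ref{lem:sections} shows that its sections form a space of dimension at most $r(A\cdot L^{n-1})(rc'q)^{n-1}$. We sum these bounds and use $lD\cdot L^{n-1}\leq rc'qL^n$.
\end{proof}

\begin{lemma}\label{lem:wedge}
Let $q\gg0$ and $\cB=E\otimes W_{2a}$. Let $\sigma\colon\cO(D)\to\bigwedge^R\cB$ be a nonzero map, where $D$ is a divisor on $Y^\circ$. Then $D\cdot L^{n-1}\leq c'RL^n$. If $D=0$, then $\ord_x\sigma\leq wc'R$.
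\end{lemma}

\begin{proof}
By duality $W_{2a}^\vee\cong F_*\cO(-2aH)$. The powers of the ideal of the diagonal filter $F^*W_{2a}^\vee$ by subbundles, and the graded pieces are quotients of the bundles $S^j\Omega(-2aH)$ with $j\leq n(q-1)$. By \eqref{eq:gen} and \eqref{eq:FE}, there is an $m$ with $mh\leq c'q$ such that the graded pieces of $F^*\cB^\vee$ become generically generated after a twist by $mH$. Hence $F^*\bigwedge^R\cB^\vee$ has a filtration whose graded pieces become generically generated after a twist by $RmH$.

Restrict $F^*\sigma^\vee$ to the first step of this filtration on which it is nonzero. It factors through a graded piece. Applying it to a suitable global section, we obtain a nonzero section of $RmH-qD$ of order at least $q\ord_x\sigma$ at $x$. Both assertions follow, the second one from (d).
\end{proof}

\subsection{Construction of the divisor}

\begin{proof}[Proof of Proposition~\ref{prop:divisor}]
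\emph{Step 1: a section of high order.}
Put $\ell=2^{2n+3}wc'$. Then $4nw\ell=2^{n+9}n^5(2n)^{6n}$, and $2^{n+11}n^5\leq(2n)^{3n}$ for $n\geq3$. Hence $2r(4nw\ell)^n\leq(2n)^{9n^2}$. By (e) and \eqref{eq:N},
\[
h^1(E)\,N_a>2rL^n(\ell q)^n .
\]
Consider the exact sequence
\[
H^0(E\otimes Q_a)\longrightarrow H^1(E)\otimes V_a\longrightarrow H^1(E\otimes W_a).
\]
By Lemma~\ref{lem:h1} and the inequality $rc'\leq\ell$, the image of the first map has dimension greater than $r(\ell q)^n$. Vanishing to order $\ell$ at $x$ imposes at most $r(\ell q)^n$ conditions on a section of $E\otimes Q_a$. So there is a section $\tau$ of $\mathfrak m_x^\ell(E\otimes Q_a)$ whose image $u\in H^1(E)\otimes V_a$ is nonzero. Choose local lifts $\tau_\alpha$ of $\tau$ to $E\otimes W_a$ on an open cover. The differences $u_{\alpha\beta}=\tau_\alpha-\tau_\beta$ are sections of $E\otimes V_a$ and represent $u$.

\smallskip
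\emph{Step 2: its annihilator.}
Multiplication by $\tau$ defines a map $V_a\otimes\cO\to E\otimes Q_{2a}$. Let $\cK$ be its kernel and $\rho$ its rank, and put $R=rN_{2a}+\rho$. Choose $g_1,\dots,g_\rho\in V_a$ such that the $g_j\tau$ are generically independent. Take the wedge product of a trivializing section of $\det(E\otimes V_{2a})$ with $g_1\tau_\alpha\wedge\dots\wedge g_\rho\tau_\alpha$. The result does not depend on the lift. It is a nonzero global section of $\bigwedge^R\cB$ of order at least $\ell\rho$ at $x$. Lemma~\ref{lem:wedge} gives $\ell\rho\leq wc'R$, so
\[
2^{2n+3}\rho\leq2^{2n+1}N_a+\rho .
\]
Thus $\rho\leq N_a/2$, and $\cK$ has rank $\kappa\geq N_a/2$.

The preimage in $\cB$ of the image of our map has rank $R$ and first Chern class $-c_1(\cK)$. By the other half of Lemma~\ref{lem:wedge},
\begin{equation}\label{eq:degK}
-c_1(\cK)\cdot L^{n-1}\leq c'RL^n\leq C_n\kappa .
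\end{equation}

\smallskip
\emph{Step 3: a common factor.}
If $g$ is a local section of $\cK$, then $g\tau_\alpha$ is a section $\psi_\alpha(g)$ of the subsheaf $E\otimes V_{2a}$ of $\cB$. We have
\[
g'\psi_\alpha(g)=g\,\psi_\alpha(g')\ \text{ in }E\otimes V_{3a},\qquad\psi_\alpha(g)-\psi_\beta(g)=g\,u_{\alpha\beta}\ \text{ in }E\otimes V_{2a}.
\]
Indeed, these identities hold in $E\otimes W_{3a}$ and $E\otimes W_{2a}$, and the first map in \eqref{eq:Q} is injective.

A point $y$ of the affine cone over $Y'$ defines a ring homomorphism $\bigoplus V_m\to\overline{\mathbb F}_p$, which we apply to these identities. Fix a nonzero rational section $g_0$ of $\cK$. For general $y$, the rational function $g_0(y)$ on $Y$ and the class $u(y)\in H^1(E)$ are both nonzero. The rational sections
\[
\varphi_\alpha=\psi_\alpha(g_0)(y)/g_0(y)
\]
of $E$ satisfy $\varphi_\alpha-\varphi_\beta=u_{\alpha\beta}(y)$. Their polar divisors therefore glue to an effective divisor $P_y$ on $Y^\circ$. It is nonzero, since otherwise $u(y)$ would be a coboundary. For every local section $g$ of $\cK$, the product $g(y)\varphi_\alpha=\psi_\alpha(g)(y)$ is regular. So evaluation at $y$ maps $\cK$ into $\cO(-P_y)$.

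Evaluations at general points span the dual of $V_a$. We can therefore choose $y_1,\dots,y_\kappa$ such that $\cK\to\bigoplus_j\cO(-P_{y_j})$ is injective. Taking determinants and using \eqref{eq:degK}, we get $\sum_jP_{y_j}\cdot L^{n-1}\leq C_n\kappa$. Hence some $P_{y_j}$ has degree at most $C_n$, and we let $A$ be one of its components.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
By \cite{BCHM}, the movable part $P$ of $D$ is a nef and big $\Q$-divisor on some minimal model $Y$. Adding a small ample divisor to $P/2$, we obtain an ample $\Q$-divisor $L'\leq D$ on $Y$ with $L'^n\geq2^{-n}\vol(D)$. It suffices to prove the theorem for $L'$.

If Proposition~\ref{prop:unbal} applies to $L'$, we take $M=K_\cF$ and conclude by \eqref{eq:AI} and Lemma~\ref{lem:fol}. Otherwise $L'=sL$, with $L$ balanced and $s>(L'^n)^{1/n}/w$. We claim that some prime divisor $M$ satisfies $M\leq C_nL$, which finishes the proof. By Proposition~\ref{prop:codim} we may assume (N). The claim then follows from \eqref{eq:hodge}, Proposition~\ref{prop:divisor} and Lemma~\ref{lem:degree}.
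\end{proof}

\section{Proof of Theorems~\ref{thm:cone} and~\ref{thm:bounded}}\label{sec:cone}

Let $X$ have a large Hodge number. We write $C$ for its open big cone, $C_+=\Eff^+(X)$, and $\Gamma$ for the image of $\Bir(X)$ in $\mathrm{GL}(\Lambda)$. Theorem~\ref{thm:short} bounds the volumes of the vertices of the convex hull of $C\cap\Lambda$, and this leads to a fundamental domain on $C_+$. We then prove that every class in $C_+$ is effective.

We use the following results of Looijenga \cite[\S4]{Loo}. Assume that $\Gamma$ has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$. Then:
\begin{itemize}
\item[(L1)] $\Gamma$ has a rational polyhedral fundamental domain on $C_+$;
\item[(L2)] every face of $C_+$ is cut out by an integral linear form which is nonnegative on $C$.
\end{itemize}

\subsection{Classes of bounded volume}

Let $D\in C\cap\Lambda$ and put $v=\delta^{-n}$. By Theorem~\ref{thm:short},
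\begin{equation}\label{eq:mid}
\vol(D)>v\quad\Longrightarrow\quad D\pm M\in C\ \text{ for some nonzero }M\in\overline C\cap\Lambda .
\end{equation}
Let $\phi\colon X\dashrightarrow Z$ be the ample model of $D$ \cite{BCHM}. The variety $Z$ has canonical singularities and trivial canonical class. The divisor $D_Z=\phi_*D$ is an ample Weil divisor of volume $\vol(D)$, and $D=\phi^*D_Z+N$ with $N$ effective and $\phi$-exceptional. By Birkar's theorem \cite[Cor.~1.6]{Bir}, the $n$-dimensional klt varieties with trivial canonical class which carry a nef and big Weil divisor of volume at most $v$ form a bounded family.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Choose $D\in C\cap\Lambda$ of least degree with respect to an ample divisor. By \eqref{eq:mid} we have $\vol(D)\leq v$, so its ample model lies in Birkar's family.
\end{proof}

\begin{proposition}\label{prop:extreme}
The group $\Gamma$ has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$.
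\end{proposition}

\begin{proof}
Let $D$ be an extreme point. Then $\vol(D)\leq v$ by \eqref{eq:mid}. The coefficient in $N$ of each prime divisor $A$ is less than $1$, since otherwise $D\pm A$ would both be big.

In a bounded family of klt varieties, the Cartier indices of $\Q$-Cartier Weil divisors are bounded \cite{HJ}. By effective base point freeness \cite{Kol} and Castelnuovo--Mumford regularity, $mD_Z$ is then very ample for some $m=m(n)$. We now apply the two finiteness theorems of Serebrennikov \cite{Ser}, in their klt form. First, crepant birational klt varieties with trivial canonical class and with very ample divisors of bounded degree fall into finitely many isomorphism classes. Second, the automorphism group of such a variety has finitely many orbits on the ample Cartier classes of a given volume.

So there are finitely many pairs $(Z,D_Z)$, up to isomorphism and numerical equivalence. An isomorphism between two of them induces an element of $\Bir(X)$. Hence the classes $\phi^*D_Z$ form finitely many $\Gamma$-orbits. Each such class determines $\phi$, and $N$ lies in a bounded subset of the span of the $\phi$-exceptional divisors. This leaves finitely many possibilities for the lattice point $D$.
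\end{proof}

In particular (L1) and (L2) hold.

\subsection{Effectivity on the boundary}

In this subsection we assume (GMM).

\begin{lemma}\label{lem:dominate}
For every nonzero $p\in\overline C\cap\Lambda$ there are $\lambda>0$ and a nonzero $\Q$-effective class $e\in\Lambda$ with $\lambda e\leq p$.
\end{lemma}

\begin{proof}
Write $p=P+N$ with $P\in\overline{\Mov}(X)$ and $N$ an effective $\R$-divisor \cite{Nky}. If $N\neq0$, we take one of its components. So assume that $p=P$, and let $A$ be ample. Then $\vol(A+tp)\geq nt\,A^{n-1}\cdot p$. For the class of a linear system without fixed components this is seen on a resolution of the base locus, and the general case follows by continuity. Thus the volume tends to infinity with $t$.

Theorem~\ref{thm:short} gives nonzero $\Q$-effective classes $e_t\in\Lambda$ and numbers $s_t\to\infty$ with $s_te_t\leq A+tp$. By (L2), the smallest face of $C_+$ containing $p$ is cut out by an integral form $\eta$. We have $0\leq\eta(e_t)\leq\eta(A)/s_t$, so $\eta(e_t)=0$ for large $t$. Hence $e_t$ lies in this face. Since $p$ is in its relative interior, the lemma follows.
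\end{proof}

\begin{proposition}\label{prop:effective}
One has $C_+=\Eff(X)$.
\end{proposition}

\begin{proof}
We must show that a nonzero $M\in\overline C\cap\Lambda$ is $\Q$-effective. Let $\Phi_0$ be the smallest face of $\overline C$ containing $M$. Let $W$ be the span of $\Phi_0\cap\Lambda$, and put $\Phi=\Phi_0\cap W$. The interior of $\Phi$ in $W$ contains $M$ and is contained in $C_+$. Let $\Psi\subseteq\Phi$ be the closed cone generated by the $\Q$-effective lattice points of $\Phi$. It is nonzero by Lemma~\ref{lem:dominate}. If $\Psi=\Phi$, then the interior point $M$ is a positive rational combination of these lattice points, and we are done.

Suppose that $\Psi\neq\Phi$. By Straszewicz's theorem, $\Phi$ has an exposed ray $\R_{\geq0}z$ not contained in $\Psi$. Let $\zeta$ be a linear form on $W$ which is nonnegative on $\Phi$ and vanishes there only on this ray. Then $\zeta$ has a positive lower bound on the nonzero lattice points of $\Psi$.

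By (L1), $C_+$ is covered by the $\Gamma$-translates of a cone generated by nonzero lattice points $p_1,\dots,p_m$. Choose $\lambda_je_j\leq p_j$ as in Lemma~\ref{lem:dominate}. If $g\in\Gamma$ and $gp_j\in\Phi$, then $ge_j\in\Psi$ and $gp_j-\lambda_jge_j\in\Phi$. So there is a constant $\theta>0$ such that $\zeta(gp_j)\geq\theta$ whenever $gp_j\in\Phi$.

Fix a large number $b$ and put $x_t=2bM+tz$ for $t\geq0$. Write $x_t=g\sum a_jp_j$ with $g\in\Gamma$ and $a_j\geq0$. If $a_j>0$, then $gp_j\in\Phi$. Hence $\sum a_j\leq2b\,\zeta(M)/\theta$, and $g^{-1}x_t$ stays in a bounded set. It follows that the number of lattice points $y$ with $0\leq y\leq x_t$ is bounded independently of $t$.

On the other hand, for large $b$ the cone $\Phi$ contains a ball around $bM$ whose radius exceeds the covering radius of $\Lambda\cap W$. For each $s\in[0,t]$, a point $y\in\Lambda\cap W$ nearest to $bM+sz$ then satisfies $0\leq y\leq x_t$. The number of these points tends to infinity with $t$, a contradiction.
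\end{proof}

\subsection{Proof of Theorem~\ref{thm:cone}}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
The unconditional statement is (L1). Assume (GMM). By Proposition~\ref{prop:effective}, $\Bir(X)$ has a rational polyhedral fundamental domain on $\Eff(X)$. Gachet, Lin, Stenger and Wang \cite{GLSW} prove that, under (GMM), this implies the movable cone conjecture, the finiteness of minimal models up to isomorphism, and the nef cone conjecture for each model. This gives (i) and (ii).

Suppose that $\Bir(X)$ is finite. By (i) and (ii), the movable cone is the union of the nef cones of finitely many marked minimal models. Each of these cones is generated by finitely many effective classes, which are semiample by (GMM). So $X$ is a Mori dream space, and its Cox ring is finitely generated \cite{HK}.

Conversely, if the Cox ring is finitely generated, then $\Eff(X)$ is rational polyhedral. The group $\Gamma$ permutes the primitive generators of its extremal rays, so it is finite. The kernel of $\Bir(X)\to\Gamma$ consists of automorphisms fixing an ample class. It is an algebraic group, and it is finite because $H^0(X,T_X)=H^0(X_{\rm reg},\Omega^{n-1})=0$. This proves (iii).
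\end{proof}

\section{Toric hypersurfaces}\label{sec:toric}

We end by applying the results to anticanonical hypersurfaces. The hypothesis becomes a count of lattice points. The polytope need not be smooth, and the divisor classes need not come from the ambient variety.

\begin{corollary}\label{cor:toric}
Let $\Delta$ be a reflexive polytope of dimension $n+1\geq4$, and let $\PP_\Delta$ be the toric variety of its face fan. Let $X$ be a $\Q$-factorial terminal crepant model of a general anticanonical hypersurface in $\PP_\Delta$. Then $X$ is a Calabi--Yau variety. If the faces of $\Delta$ of codimension at least two contain more than $(2n)^{9n^2}+n+1$ lattice points, then Theorem~\ref{thm:cone} applies to $X$.
\end{corollary}

\begin{proof}
Let $T$ be the torus of $\PP_\Delta$. A torsion class in $\Cl(X)$ defines a cyclic cover $X'\to X$ which is \'etale over $X_{\rm reg}$. Since $\pi_1(X\cap T)=\pi_1(T)$ \cite{Oka}, the variety $X'$ is birational to a nondegenerate hypersurface in a finite cover of $T$. Its resolutions have no nonzero holomorphic $i$-forms for $0<i<n$ \cite{Kho}. By \cite{GKKP} the same is true of $X'_{\rm reg}$. So $X$ is a Calabi--Yau variety in our sense. Finally, $\rho(X)+n+1$ is at least the number of lattice points in the statement \cite[\S4.4]{Bat}.
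\end{proof}

\begin{example}
Let $s_0=2$ and $s_{j+1}=s_j(s_j-1)+1$ be Sylvester's sequence, and put $d=s_0\cdots s_n$. Following \cite{ETW}, consider a general hypersurface of degree $d$ in
\[
\PP(d/s_0,\dots,d/s_n,1).
\]
It has a smooth projective crepant resolution $X$ by \cite{Sin}. The hypersurface has transversal $A_{s_n-1}$ singularities along the locus where the last two coordinates vanish. Hence
\[
\rho(X)\geq s_n>42^{\,2^{n-3}},
\]
which exceeds $(2n)^{9n^2}$ for all $n\geq14$. In each of these dimensions, Theorem~\ref{thm:cone} applies to $X$ and to every smooth projective deformation of $X$.
\end{example}

\end{document}
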